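\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\psum}{\sideset{}{^+}\sum}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\begin{center}
{\large\bf Recursion between Mumford volumes\\ of moduli spaces of vector bundles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Eynard proved that the volumes of $\Mb_{g,n}$ built from all the $\kappa$ classes obey the topological recursion. We extend his theorem to the moduli spaces of stable curves carrying a stable parabolic bundle of any rank $N$, with measures that contain all the Mumford classes of the curve and the bundle together. The spectral curve has one branch point for each irreducible representation of $U(N)$, and its function $y$ comes from a matrix integral of Kontsevich type. Rank $0$ is Eynard's theorem. Restriction to a fixed curve gives Witten's formula for intersection pairings on moduli spaces of bundles.
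\end{abstract}

\section{Introduction}

Let $\pi$ be the projection from the universal curve to $\Mb_{g,n}$, let $\omega$ be the first Chern class of $\omega_{\log}=\omega_\pi(\sum p_i)$, and let $\kappa_b=\pi_*\omega^{b+1}$. Eynard \cite{E1} proved that the Mumford volumes
\begin{equation}
\int_{\Mb_{g,n}}\exp\Big(\sum_b\tilde t_b\kappa_b+\frac12\sum_iP_i^2\psi_i\Big)
\end{equation}
obey the topological recursion of \cite{EO}. Mirzakhani's recursion \cite{Mi} is the case of $\kappa_1$ alone; see also \cite{LX}. The theorem has since been extended to spectral curves with several branch points \cite{E2,DOSS} and to $\Theta$ classes \cite{CGG,BCGS,XZ}. These extensions still integrate over $\Mb_{g,n}$ or a finite cover of it.

When the curve carries a vector bundle $E$ there are many more Mumford classes, since $\omega^b$ can be multiplied by any characteristic class of $E$ before applying $\pi_*$. Their integrals have been studied in several special cases. For a fixed smooth curve they are given by Witten's formula \cite{W2}, proved in \cite{JK,Me}. For line bundles on varying curves, Bae, Molcho and Pixton \cite{BMP} push forward certain monomials in divisor classes. The Chern characters of Verlinde bundles, which involve only the theta class, were computed in \cite{MOPPZ} and shown to obey the recursion in \cite{ABO}.

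We prove the recursion for all Mumford classes at once, in every rank and genus. The main difficulty comes from the classes with no factor $\omega$. They have no counterpart on $\Mb_{g,n}$, they move the branch points, and they change the two-point function.

\medskip\noindent{\bf The volumes.}
For $z\in\C^N$ write $|z|=\sum z_a$, $z^2=\sum z_a^2$ and $\Delta(z)=\prod_{a<b}(z_a-z_b)$. Put
\[
\A=\{\tfrac12>\beta_1>\dots>\beta_N>-\tfrac12\},\qquad \sigma=(-1)^{N(N-1)/2},\qquad \chi_{g,n}=2g-2+n .
\]
Assume $n\ge1$ and $\chi_{g,n}>0$, and fix an irrational $s\in(-\frac12,\frac12)$. For weights $\alpha=(\alpha_1,\dots,\alpha_n)\in\A^n$ and a degree $d\in\Z$, let
\begin{equation}
\nu=\sum_i|\alpha_i|+sN\chi_{g,n}-d .
\end{equation}
When $\nu=0$, the weights define a stability condition for parabolic sheaves of rank $N$ and degree $d$ on stable curves. We say that $\alpha$ is \emph{on a wall} if $\nu=0$ and some semistable sheaf is not stable. For $\nu=0$ off the walls, Gieseker's compactification
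\[
p:\U_{g,n}(\alpha)\to\Mb_{g,n}
\]
of the space of stable parabolic bundles is a smooth proper Deligne--Mumford stack (section~\ref{secmod}). For $N=1$ it is a fine compactified universal Jacobian. The restrictions on $s$ lose nothing: tensoring with $\omega_{\log}$ shifts $s$ by $1$, and a small change of $(\alpha,s)$ does not change the space.

The universal bundle $E$ has a full flag at each marked point. We normalise $E$ so that the first graded piece at $p_1$ is trivial, and we restore the freedom to twist $E$ by adding an indeterminate $u$ to all Chern roots. Let $\xi$ denote the shifted Chern roots of $E$, and $\xi_i=(\xi_{i,1},\dots,\xi_{i,N})$ those of the graded pieces at $p_i$. The \emph{Mumford classes} are
\begin{equation}
\kappa[F]=\pi_*F(\xi,\omega),\qquad F(z,\psi)\text{ a polynomial symmetric in }z\in\C^N .
\end{equation}
Let $T(z,\psi)=\sum t_FF(z,\psi)$, where $F$ runs over a basis of these polynomials and the times $t_F$ are formal variables. The theta class is
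\begin{equation}
\theta=\kappa\Big[-\tfrac12\sum_a(z_a-s\psi)^2\Big]+\sum_i\alpha_i\cdot\xi_i .
\end{equation}
Keep $\U=\U_{g,n}(\alpha^0)$ fixed and let $\alpha$ vary in a neighbourhood of $\alpha^0$ in $\A^n$. Then
\begin{equation}
\int_{\U}\exp\Big(\theta+\kappa[T]+\frac12\sum_iP_i^2\psi_i\Big)=e^{u\nu}\sum_jV^{(j)}u^j ,
\end{equation}
where the $V^{(j)}$ do not depend on $\alpha_{1,1}$. We record them in the \emph{Mumford volume}
\begin{equation}\label{defV}
V_{g,n}(P,\alpha)=\sum_d\sum_jV^{(j)}\,\delta^{(j)}(\nu),
\end{equation}
a distribution on the complement of the walls in $\A^n$. With this convention, $\partial/\partial\alpha_{i,a}$ inserts $\xi_{i,a}$.

\medskip\noindent{\bf The spectral curve.}
Split the potential into
\begin{equation}
X(z)=T(z,0),\qquad f(z,\psi)=s|z|-\tfrac12Ns^2\psi+\frac{T(z,\psi)-X(z)}{\psi}.
\end{equation}
The curve has one \emph{sheet}, a formal disc with coordinate $\zeta$, for each $k\in(\Z+\frac{N-1}2)^N$ with $k_1>\dots>k_N$. Define $z_k$ and $x_k$ by
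\begin{equation}
z_k=2\pi\ii k+\nabla X(z_k),\qquad x_k=X(z_k)-\tfrac12(z_k-2\pi\ii k)^2 ,
\end{equation}
and introduce the formal Gaussian integral
\begin{equation}\label{gauss}
\langle\varphi\rangle_k=e^{x_k/\psi}\Big[e^{-\psi\nabla^2/2}\Big(e^{-X(z)/\psi}\sum_{w\in S_N}\mathrm{sgn}(w)\,\varphi(wz)\Big)\Big]_{z=2\pi\ii k}.
\end{equation}
By stationary phase at $z_k$, this is a power series in $\psi$ with constant term
\begin{equation}\label{const}
\det\big(1-X''(z_k)\big)^{-1/2}\sum_w\mathrm{sgn}(w)\,\varphi(wz_k).
\end{equation}
Write $(\sum c_a\psi^a)^\vee=\sum c_a\,\zeta^{2a+1}/(2a+1)!!$. On the sheet $k$ we set
\begin{equation}\label{curve}
x=x_k+\frac{\zeta^2}2,\qquad y=y_k(\zeta)=v_k^\vee,\qquad v_k(\psi)=\frac1{N!}\big\langle\Delta\,e^{-f}\big\rangle_k .
\end{equation}

Sums over sheets are regularised by a rule that is one-sided in each coordinate:
\begin{equation}
\psum_mF(m)=\lim_{\delta\downarrow0}\ \lim_{\rho\uparrow1}\ \sum_m\rho^{|m|}e^{2\pi\ii\delta m}F(m).
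\end{equation}
All our summands extend to symmetric functions of $k$ that vanish when two coordinates coincide, and $\sum^+_k$ means $1/N!$ times the iterated sum over the coordinates. Lemma~\ref{lemsum} shows that these sums exist and evaluates them with Bernoulli polynomials. Matrices indexed by sheets are multiplied using $\sum^+$.

The two-point function between $(k,\zeta)$ and $(l,\zeta')$ is
\begin{equation}
W_{0,2}=\Big(\frac{\delta_{kl}}{(\zeta-\zeta')^2}+\sum_{a,b\ge0}B^{a,b}_{kl}\frac{\zeta^{2a}\zeta'^{2b}}{(2a-1)!!\,(2b-1)!!}\Big)d\zeta\,d\zeta' .
\end{equation}
To define its coefficients, put $B(\psi,\psi')=\sum B^{a,b}\psi^a\psi'^b$ and $A_k(\beta)=\det(e^{2\pi\ii\beta_ak_b})$. At $t=0$,
\begin{equation}\label{B0}
B_{kl}(\psi,\psi')=\int_\A\overline{A_k(\beta)}A_l(\beta)\,\frac{1-e^{-\beta^2(\psi+\psi')/2}}{\psi+\psi'}\,d\beta .
\end{equation}
The times then move the branch points $x_k$, and $B$ varies by Rauch's formula. Let a dot denote $\sum t_F\,\partial/\partial t_F$, and let $H$ be the diagonal matrix with entries $H_k=\dot x_k=X(z_k)$. The formula is
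\begin{equation}\label{rauch}
\dot B^{a,b}=HB^{a+1,b}+B^{a,b+1}H+B^{a,0}HB^{0,b}.
\end{equation}
Since $H=O(t)$, it determines $B$ order by order.

\begin{theorem}\label{main}
Set $W_{0,1}=0$. Writing $K=\{q_1,\dots,q_n\}$, $q=(k,\zeta)$ and $\bar q=(k,-\zeta)$, define
\begin{equation}\label{TR}
\begin{aligned}
W_{g,n+1}(q_0,K)=\psum_k\ \Res_{\zeta\to0}\ &\frac{\int_q^{\bar q}W_{0,2}(q_0,\cdot)}{2\big(y(q)-y(\bar q)\big)dx(q)}\Big[W_{g-1,n+2}(q,\bar q,K)\\
&+\sum_{h=0}^g\sum_{J\subset K}W_{h,1+\#J}(q,J)\,W_{g-h,1+n-\#J}(\bar q,K\setminus J)\Big].
\end{aligned}
\end{equation}
Then, in every rank and to all orders in all the times, the following identity of distributions in $\alpha$ holds off the walls, with $q_i=(k^i,\zeta_i)$:
\begin{equation}\label{mainformula}
\boxed{V_{g,n}(P,\alpha)=\sigma^{g-1}\!\!\sum_{k^1,\dots,k^n}\ \Res_{\zeta_1,\dots,\zeta_n\to0}W_{g,n}(q_1,\dots,q_n)\prod_{i=1}^n\Big(e^{P_i^2\psi/2}\langle e^{\alpha_i\cdot z}\rangle_{k^i}\Big)^{\!\vee}\!(\zeta_i)}
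\end{equation}
\end{theorem}

For $N=0$ there is one sheet, there are no weights and no factor $\delta(\nu)$, and $B=0$. The statement is then Eynard's theorem, up to normalisation. Since $\theta$ is itself a combination of the classes that can be inserted, we also get:

\begin{corollary}
The recursion \eqref{TR} computes every intersection number of the classes $\kappa[F]$, $\psi_i$ and $\xi_{i,a}$ on every $\U_{g,n}(\alpha)$.
\end{corollary}

We prove a stronger statement, Theorem~\ref{thgraph}, which computes the push-forward of the whole measure to $\Mb_{g,n}$. The steps are the following.
\begin{itemize}
\item We compute the push-forward at $t=0$. The answer is what the large level limit of \cite{MOPPZ} suggests. We derive it from Witten's volume formula, a gluing formula and an argument of Teleman \cite{Te}.
\item We show that inserting a Mumford class amounts to adding a marked point with a special weight. This gives a differential equation in the times. It combines the usual treatment of $\kappa$ classes \cite{AC,E1} with the idea of differentiating volumes in the holonomies \cite{Li}.
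\item We show that a sum over stable graphs solves the same equation. The special weight is approached from one side, which is the origin of $\sum^+$.
\item We pass from the graph sum to the recursion by \cite{E2,DOSS}.
\end{itemize}

In section~\ref{secex} we check an example directly and specialise the measure. In particular we solve \eqref{rauch} in closed form when $X(z)=\sum_ah(z_a)$, which covers all measures in rank one.

\section{Proof of the theorem}

\subsection{The moduli spaces}\label{secmod}

A \emph{parabolic sheaf} on a stable pointed curve is a torsion-free sheaf $F$, of rank $N$ on every component, with quotients $F|_{p_i}=Q_{i,N}\to\dots\to Q_{i,1}$, where $\dim Q_{i,a}=a$. Its degree is $\chi(F)+N(g-1)$, and the $a$-th graded piece at $p_i$ is $\ker(Q_{i,a}\to Q_{i,a-1})$. We give $Q_{i,a}$ the weight $c_{i,a}=\alpha_{i,a}-\alpha_{i,a+1}$, with $\alpha_{i,N+1}=-\frac12$.

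For the gluing formula we need slightly more general \emph{decorated sheaves}. The curve may be disconnected. There are finitely many quotients $Q_j$ with weights $c_j>0$, each a quotient of the fibre at one marked point or of the sum of the fibres at two. The weights involving any one point add up to less than $1$.

For $F'\subset F$, let $Q_j(F')$ be its image in $Q_j$, and let $r(F')$ be the sum over components of the rank of $F'$ times the degree of $\omega_{\log}$. With $\mu=s-\frac12$, put
\begin{equation}
e(F')=\chi(F')-\sum_jc_j\dim Q_j(F')-\mu\,r(F').
\end{equation}
We assume $e(F)=0$, which for parabolic sheaves means $\nu=0$. The sheaf is \emph{stable} (\emph{semistable}) if $e(F')<0$ ($\le0$) for all $F'\ne0,F$.

Saturating $F'$ increases $e$, so it suffices to test saturated subsheaves. Up to an integer, $e(F')$ is one of finitely many affine functions of the weights and $s$. Strict inequalities therefore persist under small changes of these parameters, uniformly in $F$ and $F'$.

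Call $\alpha$ \emph{general} if $\sum_{(i,a)\in J}\alpha_{i,a}+js\notin\frac12\Z$ for every set $J$ and every $0<j<N\chi_{g,n}$. General weights are off the walls. Since $s$ is irrational, almost all weights with $\nu=0$ are general.

The next lemma adapts Simpson's construction \cite{Si}. Take a family of curves over a smooth projective base, write $F(m)=F\otimes\omega_{\log}^m$, and fix $\chi(F)$ on each connected component. Let $V$ be a vector space graded by the connected components, with graded dimension $\chi(F(m))$. Let $Y$ be the projective scheme of quotients $V\otimes\mathcal O(-m)\to F$, of rank $N$ on every component but possibly with torsion, together with the $Q_j$. The graded automorphisms of $V$ act on $Y$. Put $\Lambda_j=c_1(R\pi_*F(j))$ and $\rho=(m+\mu)/(l-m)$, and polarise $Y$ by the real ample class
\[
\rho\Lambda_l+\sum_jc_j\,c_1(Q_j)-(1+\rho)\,c_1(V).
\]

\begin{lemma}\label{lemgit}
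For $l\gg m\gg0$, chosen independently of the weights, a point of $Y$ is semistable if and only if $F$ is semistable and $V=H^0(F(m))$.
\end{lemma}

\begin{proof}
The Hilbert--Mumford criterion asks that every graded subspace $V'\subset V$, generating a subsheaf $F'$, satisfy
\begin{equation}\label{HM1}
\rho\,\chi(F'(l))+\sum c_j\dim Q_j(F')\ge(1+\rho)\dim V' .
\end{equation}
This is equivalent to
\begin{equation}\label{HM2}
e(F')\le(1+\rho)\big(\chi(F'(m))-\dim V'\big).
\end{equation}
For fixed $m$ these $F'$ form a bounded family, so for $l\gg m$ the term of \eqref{HM2} containing $\rho$ has absolute value less than $1$.

Semistable sheaves form a bounded family, since $\chi$ is bounded above on their subsheaves. Let $F$ be one, with $V=H^0(F(m))$. Apply Simpson's bound on sections \cite[\S1]{Si} to the Harder--Narasimhan factors of $F'$. It gives a constant $c$ such that, for large $m$, the inequality $\chi(F')<-c$ implies $h^0(F'(m))\le(m+\mu)r(F')-1$, and hence \eqref{HM2}. The other subsheaves form a bounded family. They have $H^1(F'(m))=0$, so the right side of \eqref{HM2} is nonnegative and \eqref{HM2} holds again.

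Conversely, assume \eqref{HM2}. The case $F'=0$ shows that $V\to H^0(F(m))$ is injective. If $H^1(F(m))\ne0$, there is a nonzero map $F(m)\to\omega_C$ on some connected component. The kernel of $V\to H^0(\omega_C)$ then has bounded codimension and generates a subsheaf with $r(F')<r(F)$, which contradicts \eqref{HM2} for large $m$. So $V=H^0(F(m))$. A subsheaf of length one has $e>0$ and violates \eqref{HM2}, so $F$ is torsion-free.

Finally, suppose $e(F'')>0$; such subsheaves form a bounded family. Take $V'=H^0(F''(m))$. The left side of \eqref{HM1} can only increase when $F'$ is replaced by $F''\supset F'$. So \eqref{HM2} holds for $F''$ and gives $e(F'')\le0$, a contradiction.
\end{proof}

Off the walls, stable parabolic sheaves modulo scalars therefore form a stack that is proper over $\Mb_{g,n}$. To have a universal \emph{bundle}, we pass to Gieseker's model \cite{Gi,NS,Sc}. A point of $\U_{g,n}(\alpha)$ is a prestable pointed curve $C'$, with stabilisation $q:C'\to C$, and a vector bundle $E$ on $C'$ with flags and a trivialisation of $Q_{1,1}$, such that:
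\begin{itemize}
\item $q^*q_*E\to E$ is onto, and $E$ has positive degree on each contracted component;
\item $q_*E$ is a stable parabolic sheaf.
\end{itemize}
Since $q_*E$ is torsion-free, $q$ only contracts chains of rational curves to nodes.

These conditions are open in the stack of flagged bundles on prestable curves. So $\U_{g,n}(\alpha)$ is smooth, $p$ is flat with reduced fibres, and the locus $C'=C$ is dense in every fibre. Every torsion-free sheaf of uniform rank has the form $q_*E$ \cite{NS,Sc}, and so it is a limit of bundles on smooth curves. For given $F$, the pairs $(C',E)$ are the stable maps to the Grassmannian of rank $N$ quotients of $F$ that have genus $g$, degree one over $C$, and $\chi(E)=\chi(F)$. Hence $\U_{g,n}(\alpha)$ is proper, and birational to the stack of stable sheaves.

By Grothendieck--Riemann--Roch, $\Lambda_j$ is affine in $j$ modulo classes from $\Mb_{g,n}$. For $\nu=0$, the same theorem gives
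\begin{equation}\label{thetadet}
\theta=\sum_jc_j\,c_1(Q_j)-\Lambda_0+\mu(\Lambda_1-\Lambda_0)+N\lambda_1-\tfrac12Ns^2\kappa_1 ,
\end{equation}
where $\lambda_1$ is the Hodge class. So $\theta$ is the polarisation of Lemma~\ref{lemgit}, up to a class from the base that does not depend on the weights.

We define
\begin{equation}
Z_{g,n}(\alpha)=p_*\exp(\theta+\kappa[T]),
\end{equation}
and regard it, by the rule \eqref{defV}, as a distribution with values in $H^*(\Mb_{g,n},\C)$.

\subsection{The initial condition}

In this section $t=0$. Then $Z_{g,n}$ is a measure, namely $\delta(\nu)$ times a bounded piecewise polynomial class. Its part of degree zero is the symplectic volume of the moduli space of flat connections. This is given by Witten's formula \cite{W1,Li,AMW}:
\begin{equation}\label{witten}
\Vol_{g,n}(\alpha)=\sigma^{g-1}\sum_k\Big(\frac{e^{2\pi\ii s|k|}}{\Delta(2\pi\ii k)}\Big)^{\chi_{g,n}}\prod_iA_k(\alpha_i).
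\end{equation}
The references treat $SU(N)$. One passes to $U(N)$ through the covering of degree $N^{2g}$ by the fixed determinant space times the Jacobian, where the Jacobian has volume $N^g$. The factor $\delta(\nu)$ comes from summing over the translates of $k$ by $\Z(1,\dots,1)$.

The $A_k$ form an orthonormal basis of $L^2(\A)$. With $\beta^*=(-\beta_N,\dots,-\beta_1)$, they satisfy $A_k(\beta^*)=\sigma\overline{A_k(\beta)}$. We shall substitute \eqref{witten} into integrals over pairs of weights $(\beta,\beta^*)$. This is justified by Abel summation: damping the series convolves $\Vol$ with a Poisson kernel in one argument, and the density of $\Vol$ is bounded, and continuous at general weights.

\begin{lemma}\label{lemint}
Over $\M_{g,n}$ we have $Z_{g,n}=\Vol_{g,n}\prod_ie^{-\alpha_i^2\psi_i/2}$.
\end{lemma}

\begin{proof}
Let $D$ be the dimension of the fibres of $p$, and let $\hat\theta=\theta+\frac12\sum\alpha_i^2\psi_i$. It suffices to show that $\hat\theta^{D+1}=0$ over $\M_{g,n}$. This identity is polynomial in $(\alpha,s)$ subject to $\nu=0$, so we may take $\alpha$ and $s$ rational.

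The flags then turn $E$ into a bundle $\hat E$ on the orbifold curve obtained by taking roots of the marked points. If $E=\bigoplus L_a$ compatibly with the flags, then $\hat E=\bigoplus L_a(-\sum_i\alpha_{i,a}p_i)$. Since $p_i$ has self-intersection $-\psi_i$, we get $\hat\theta=\theta_1+\theta_2$, where
\[
\theta_1=-\frac1{2N}\pi_*\mathrm{ch}_2(\mathrm{End}\,\hat E),\qquad\theta_2=-\frac1{2N}\pi_*\big(c_1(\hat E)-Ns\omega\big)^2 .
\]
By the theorem of Mehta and Seshadri \cite{MS}, $\mathbb P(\hat E)$ is an irreducible flat $PU(N)$-bundle on each curve. It is therefore pulled back from the universal family over the quotient of $\mathcal T_{g,n}\times\mathrm{Rep}$ by the mapping class group. Here $\mathcal T_{g,n}$ is Teichm\"uller space, and the space $\mathrm{Rep}$ of representations is an orbifold of real dimension $2(D-g)$.

We now use Bott's vanishing argument. The universal bundle has a flat partial connection along the leaves on which the representation is constant. Extend it to a connection. The curvature lies in the ideal $I$ generated by the one-forms of $\mathrm{Rep}$, so $\theta_1$ is represented by a form in $I^2$. Hence $\theta_1^{D-g+1}=0$. The same argument, applied to a power of the degree zero $\mathbb Q$-line bundle $\det\hat E\otimes\omega_{\log}^{-Ns}$, gives $\theta_2^{g+1}=0$.
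\end{proof}

Let $\iota$ be a gluing map to $\Mb_{g,n}$, either from $\Mb_{g-1,n+2}$ or from a product of two moduli spaces. Let $\tilde Z$ be $Z_{g-1,n+2}$ or the product of the two $Z$'s, respectively.

\begin{lemma}\label{lemglue}
For general $\alpha$, we have $\iota^*Z_{g,n}(\alpha)=\int_\A\tilde Z(\alpha,\beta,\beta^*)\,d\beta$.
\end{lemma}

This is an equality of the coefficients of $\delta(\nu)$. In the separating case, the second delta function restricts $\beta$ to slices on which $|\beta|$ is constant. In both cases the new weights are general for almost every $\beta$ that occurs, so the lemma can be iterated.

\begin{proof}
In degree zero, the lemma follows from \eqref{witten} by orthogonality. For the other degrees, pull back to a smooth projective variety $S$ that is generically finite over the source of $\iota$. This is injective on cohomology. Let $\tilde C\to S$ be the family of curves, with extra marked points $o,o'$, and let $C$ be the glued family.

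Following \cite{Bh,NR}, consider sheaves $\tilde F$ on $\tilde C$ with flags at $p_1,\dots,p_n$ and an $N$-dimensional quotient $Q$ of $\tilde F_o\oplus\tilde F_{o'}$. Let $\mathcal P\to S$ be the space of those for which $F=\ker(\tilde F\to Q)$ is a stable sheaf of degree $d$ on $C$. On the dense locus where $F$ is locally free, $\mathcal P$ coincides with the pull-back of $\U_{g,n}(\alpha)$.

Saturated subsheaves of $\tilde F$ and of $F$ correspond, and they have the same $e$ if $Q$ has weight $1$. As $\alpha$ is general, it follows that for small $a>0$, $\mathcal P$ is the space of semistable decorated sheaves with weight $1-2a$ on $Q$ and weight $a$ on each of $\tilde F_o$ and $\tilde F_{o'}$. Let $\theta_a$ be the class \eqref{thetadet} for these weights. Since $R\pi_*F=R\pi_*\tilde F-Q$, it tends to $\theta$ as $a\to0$. By flatness of $p$, the class $\iota^*Z_{g,n}$ is the limit of the push-forward of $e^{\theta_a}$ to $S$.

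By Lemma~\ref{lemgit} and the Kempf--Ness theorem, $\mathcal P$ is a symplectic quotient, fibrewise over $S$:
\[
\mathcal P=(M\times\mathrm{Gr})/\!/(U_V\times U(N)^2).
\]
In the separating case there is one such quotient for each splitting of the degree. Here $U_V$ is the graded unitary group of $V$. The space $M$ parametrises flagged quotients $\tilde F$ with two linear maps $V\to\C^N$ that factor through $\tilde F_o$ and $\tilde F_{o'}$. The space $\mathrm{Gr}$ is the Grassmannian of $N$-dimensional quotients of $\C^N\oplus\C^N$, with class $(1-2a)c_1(Q)$, and $U(N)^2$ is reduced at level $a$.

The two components of the moment map of $\mathrm{Gr}$ are the diagonal blocks of $1-2a$ times a projector of rank $N$. Their spectra are thus $\beta+\frac12-a$ and $\beta^*+\frac12-a$, for a unique $\beta$ with
\begin{equation}\label{shrunk}
\tfrac12-a\ge\beta_1\ge\dots\ge\beta_N\ge a-\tfrac12 .
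\end{equation}
Where these inequalities are strict, $\beta$ is the moment map of a free action of $U(1)^N$ that commutes with $U(N)^2$ (Thimm's construction). The reduced space at $\beta$ is the product of the two coadjoint orbits with these spectra. Replacing $\mathrm{Gr}$ by this product gives, again by Lemma~\ref{lemgit}, the space of semistable parabolic sheaves with weights $(\alpha,\beta,\beta^*)$, together with its class $\theta$.

So $\beta$ descends to $\mathcal P$, and these moduli spaces are its reduced spaces. Call a point of $\mathcal P$ \emph{good} if $\tilde C$ is smooth, the inequalities \eqref{shrunk} are strict, and $(\alpha,\beta,\beta^*)$ is general. Stable sheaves are simple, so the torus acts freely on the good locus, modulo its diagonal circle in the separating case. For a closed form $\gamma$ on $S$, the Duistermaat--Heckman formula now shows that the integral of $e^{\theta_a}\gamma$ over the good locus is $\int d\beta\int_S\tilde Z\gamma$, with $\beta$ ranging over \eqref{shrunk}.

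It remains to show that the good locus has full measure for small $a$. Over a smooth curve $\tilde C$, the fibre of $\mathcal P$ is smooth and the bad locus is the zero set of a real-analytic function. In each connected component, the bad locus is therefore either null or everything. As $a\to0$, the volume of each component has a positive limit, and the total volume tends to $\Vol_{g,n}(\alpha)$. By the degree zero case, the volume of the good locus also tends to $\Vol_{g,n}(\alpha)$. So no component is entirely bad.
\end{proof}

Below, $\Gamma$ runs over the stable graphs of type $(g,n)$, $\iota_\Gamma$ is the corresponding gluing map, and $\psi,\psi'$ are the cotangent classes at the two ends of an edge.

\begin{proposition}\label{propzero}
At $t=0$, as measures on $\A^n$,
\begin{equation}\label{zero}
Z_{g,n}=\sum_\Gamma\frac{\iota_{\Gamma*}}{\#\Aut\,\Gamma}\int\prod_v\Vol_v\ \prod_ie^{-\alpha_i^2\psi_i/2}\ \prod_e\frac{1-e^{-\beta_e^2(\psi+\psi')/2}}{\psi+\psi'}\,d\beta_e ,
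\end{equation}
where the two ends of the edge $e$ carry the weights $\beta_e\in\A$ and $\beta_e^*$.
\end{proposition}

\begin{proof}
Call the right side $Z'_{g,n}$. It clearly satisfies Lemma~\ref{lemint}. It also satisfies Lemma~\ref{lemglue}, by the usual computation for such sums \cite[\S2]{PPZ}: $\Vol$ satisfies that lemma, and the self-intersection of the boundary divisor turns $1$ into $e^{-\beta^2(\psi+\psi')/2}$, the product of the two new leg factors. We prove $Z=Z'$ by induction on $\chi_{g,n}$, following \cite{Te}.

Fix $(g,n)$, work in cohomological degrees at most $2\dim\Mb_{g,n}$, and take $G$ large. In these degrees and for $g_0\ge G$, the ring $H^*(\M_{g_0,n_0})$ is a polynomial ring in the $\psi$ classes over $H^*(\M_{g_0})$ \cite{Ha,Lo}.

For a curve in $\Mb_{g+G,n}$, let $(g_0,n_0)$ be the type of the normalised component through $p_1$. Let $O$ be the open set on which $g_0\ge G$ and $\chi_{g_0,n_0}>2G$. It is a union of smooth strata, each a finite quotient of
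\[
\M_{g_0,n_0}\times\prod_j\Mb_{g_j,n_j},\qquad\chi_{g_j,n_j}<\chi_{g,n},
\]
where $j$ labels the connected components of the rest of the curve. By the two lemmas and the induction hypothesis, $Z-Z'$ vanishes on each stratum. Equality of measures is enough on the factors $\Mb_{g_j,n_j}$, because their weights vary freely when $p_1$ lies on the first factor.

Add the strata in order of decreasing $\dim\M_{g_0,n_0}$. Each is then closed in the open set built so far. Its normal bundle has Euler class $\prod(-\psi-\psi')$, taken over the nodes on the first factor, and this is not a zero divisor in our range of degrees. By the Gysin sequence, $Z-Z'$ vanishes on $O$.

Now add to $O$ the divisor $\M_{G,2}\times\Mb_{g,n}$, with $p_1$ on the first factor. The restriction of $Z-Z'$ to this divisor is a multiple of $\psi+\psi'$, where $\psi'$ belongs to the first factor. In the stable range we may set $\psi'=-\psi$, and send the other $\psi$ class of $\M_{G,2}$ and $H^{>0}(\M_G)$ to zero. We obtain
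\[
\int_\A\Vol_{G,2}(\alpha_1,\beta^*)\,e^{\beta^2\psi/2}\,(Z-Z')_{g,n}(\beta,\alpha_2,\dots,\alpha_n)\,d\beta=0 .
\]
By \eqref{witten}, the kernel $\Vol_{G,2}$ is diagonal in the basis $A_k$, with nonzero eigenvalues. It is therefore injective on finite measures on $\A$, and $Z_{g,n}=Z'_{g,n}$.
\end{proof}

\subsection{Mumford classes and an extra marked point}

Let $\alpha^0$ be off the walls, with $\nu=0$. Let $\mathrm{Fl}$ be the bundle of full flags of $E$ over the universal curve of $\U_{g,n}(\alpha^0)$. We give a new marked point the weight
\[
\alpha_{n+1}=\epsilon-(s,\dots,s),\qquad\epsilon_1>\dots>\epsilon_N>0 .
\]

\begin{lemma}\label{lemlight}
Let $(\alpha,\epsilon)$ be close to $(\alpha^0,0)$, and suppose that $(\alpha,\alpha_{n+1})$ satisfies $\nu=0$. Then $(\alpha,\alpha_{n+1})$ is off the walls, and there is a birational morphism $\mathrm{Fl}\to\U_{g,n+1}(\alpha,\alpha_{n+1})$. Under it, $\psi_{n+1}$ pulls back to $\omega$, and $\kappa[F]$ pulls back to
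\begin{equation}\label{pull}
\kappa[F]+\frac{F(z,\psi)-F(z,0)}{\psi}\bigg|_{z=\xi_{n+1},\ \psi=\psi_{n+1}} .
\end{equation}
\end{lemma}

\begin{proof}
A point of $\mathrm{Fl}$ gives a new point of $C'$ with a flag. If it is a node or a marked point, insert a rational component as usual and pull $E$ back. Let $C_1$ be the stabilisation of the resulting $(n+1)$-pointed curve, and $F_1$ the direct image of $E$ on $C_1$. The map $\tau:C_1\to C$ contracts at most the component through $p_{n+1}$, and $\tau_*F_1=q_*E=:F_0$. In particular $F_1$ is torsion-free. We show that it is stable.

Let $F'\neq0,F_1$ be saturated, and let $J$ be the set of indices $a$ at which $\dim Q_{n+1,a}(F')$ jumps. Then $r(F')=r(\tau_*F')+\#J$, and the flag at $p_{n+1}$ contributes $\mu\,\#J-\sum_{a\in J}\epsilon_a$ to $e(F')$. The two terms in $\#J$ cancel. Moreover $\chi(F')\le\chi(\tau_*F')$, and $Q_{i,a}(F')\supset Q_{i,a}(\tau_*F')$ for $i\le n$. Hence
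\[
e(F')\le e(\tau_*F')-\sum_{a\in J}\epsilon_a .
\]
We have $\tau_*F'\ne F_0$, because $F_0$ generates $E$. If $\tau_*F'\ne0$, then $e(\tau_*F')<0$ by stability at $\alpha^0$. If $\tau_*F'=0$, then $F'$ is supported on the contracted component, so $J$ is not empty. In both cases $e(F')<0$.

Conversely, a semistable bundle on a smooth $(n+1)$-pointed curve is $\alpha^0$-semistable once the last point is forgotten, so it comes from a unique point of $\mathrm{Fl}$. Such bundles are dense among semistable sheaves, and $\mathrm{Fl}$ is proper. So $\mathrm{Fl}$ maps onto the quotient given by Lemma~\ref{lemgit}. All points of that quotient are therefore stable, and the morphism is birational.

Finally, $E$ is pulled back from the old universal curve, and the new class $\omega$ is the old one plus $[p_{n+1}]$. Since $(\omega+[p_{n+1}])[p_{n+1}]=0$, we have $(\omega+[p_{n+1}])^b=\omega^b+[p_{n+1}]\omega^{b-1}$ for $b\ge1$. This gives \eqref{pull}.
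\end{proof}

Let $\varpi:\Mb_{g,n+1}\to\Mb_{g,n}$ be the forgetful map, and put
\[
\Phi(z,\psi)=\frac1{N!}\,\Delta(z)\,T(z,\psi)\,e^{s|z|-f(z,\psi)} .
\]
At each order in $t$ and $\psi$ this is a polynomial in $z$, and $\Phi=O(t)$.

\begin{proposition}\label{propode}
Off the walls,
\begin{equation}\label{ode}
\dot Z_{g,n}(\alpha)=\lim_{\epsilon\to0}\ \varpi_*\big[\Phi(\partial_\epsilon,\psi_{n+1})\,Z_{g,n+1}(\alpha,\alpha_{n+1})\big].
\end{equation}
\end{proposition}

\begin{proof}
Near a point where no $\nu$ vanishes, both sides are zero. Near $\alpha^0$ we compute $Z_{g,n+1}$ on $\mathrm{Fl}$. By \eqref{pull}, the exponent $\theta+\kappa[T]$ for $n+1$ points equals the exponent for $n$ points plus
\[
f(\xi_{n+1},\psi_{n+1})-s|\xi_{n+1}|+\epsilon\cdot\xi_{n+1}.
\]
The derivative $\partial_\epsilon$ inserts $\xi_{n+1}$. In the limit, the integrand for $n$ points is therefore multiplied by $\Delta(\xi_{n+1})\,T(\xi_{n+1},\psi_{n+1})/N!$. The integral of $\Delta$ over the flags is $N!$, and integration over the curve then gives $\kappa[T]$.
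\end{proof}

\subsection{Sums over sheets}

Write $[m]=1/m$ for $m\neq0$, and $[0]=0$. Call a function of finitely many variables $m_a\in\Z+\frac{N-1}2$ \emph{elementary} if it is a polynomial in the $m_a$, the $[m_a-m_b]$ and characters $e^{2\pi\ii\gamma m_a}$ with $\gamma$ real. For example, $\delta_{m,m'}=1-(m-m')[m-m']$ is elementary, and so is $1/\Delta$ extended by zero. The next lemma is a simple case of the theory of multiple Bernoulli series \cite{Sz}.

\begin{lemma}\label{lemsum}
Let $F$ be elementary. Multiply it by $e^{2\pi\ii\delta_am_a}$ for some of its variables, and sum over these variables as a Fourier series in the $\delta_a$. On a small cube $0<\delta_a<\delta_0$, the result is a finite sum of terms
\[
(\text{polynomial in }\delta)\cdot\prod_be^{2\pi\ii\delta_{(b)}m_b}\cdot(\text{elementary function of the }m_b).
\]
Here the $m_b$ are the remaining variables, and each $\delta_{(b)}$ is a sum of some of the $\delta_a$. The iterated sum $\sum^+$ is the value of this expression at $\delta=0$. In particular, it is elementary and does not depend on the order of summation.
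\end{lemma}

\begin{proof}
We have the partial fraction identity
\[
[m-b][m-c]=[b-c]\big([m-b]-[m-c]\big)+[b-c]^2(\delta_{m,b}+\delta_{m,c})+\delta_{b,c}[m-b]^2 .
\]
With it, the dependence of $F$ on one variable $m$ reduces to a character times $m^j$, $[m-m_b]^j$ or $\delta_{m,m_b}$. For $0<\gamma<1$,
\begin{equation}\label{bern}
\sum_mm^je^{2\pi\ii\gamma m}=0,\qquad\sum_{m\in\Z}[m]^je^{2\pi\ii\gamma m}=-\frac{(2\pi\ii)^j}{j!}\,\mathrm B_j(\gamma)\quad(j\ge1),
\end{equation}
where $\mathrm B_j$ is the Bernoulli polynomial. Now sum the variables one at a time. At each step, $\gamma$ is a constant plus a nonempty sum of $\delta_a$'s. For small $\delta_0$ it stays between two consecutive integers, so \eqref{bern} applies.
\end{proof}

We extend all quantities antisymmetrically in each sheet index; for instance $\delta_{kl}=\det(\delta_{k_a,l_b})$. At each order in $t$ and $\psi$, our data are then elementary:
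\begin{itemize}
\item $H_k$ is a symmetric polynomial in $k$.
\item $v_k$ is $e^{-2\pi\ii s|k|}$ times an antisymmetric polynomial, and the latter is divisible by $\Delta$. Since $\Delta$ is harmonic and invariant under diagonal translations,
\begin{equation}\label{v0}
v_k(\psi)=\Delta(2\pi\ii k)\,e^{-2\pi\ii s|k|}\,\big(1+O(t)\big).
\end{equation}
So $1/v_k$ is elementary as well.
\item $B^{a,b}_{kl}$ is a linear combination of products
\begin{equation}\label{shape}
\prod_c(-1)^{k_c-l_{w(c)}}\big(\text{polynomial in }k_c,\ l_{w(c)},\ [k_c-l_{w(c)}]\big),\qquad w\in S_N .
\end{equation}
At $t=0$ this follows by expanding the determinants in \eqref{B0}. By the proof of Lemma~\ref{lemsum}, the form \eqref{shape} is preserved by matrix products, and hence by \eqref{rauch}.
\end{itemize}
Thus \eqref{rauch} and \eqref{TR} are well defined, and matrix multiplication is associative. Also $B^{a,b}_{kl}=B^{b,a}_{lk}$.

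Let $\ell^a(\varphi)$ be the row vector whose $k$-th entry is the coefficient of $\psi^a$ in $\langle\varphi\rangle_k$. For $\varphi$ independent of $t$ and $\psi$, equations \eqref{gauss} and \eqref{const} give
\begin{equation}\label{ldot}
\dot\ell^a(\varphi)=\ell^{a+1}(\varphi)H-\ell^{a+1}(X\varphi),\qquad\ell^0(X\varphi)=\ell^0(\varphi)H .
\end{equation}

\begin{lemma}\label{lemid}
Let $\varphi$ be a polynomial times $e^{\beta\cdot z}$, with $\beta\in(-\frac12,\frac12)^N$. Then the following expressions vanish:
\[
I^{a,b}=B^{a+1,b}+B^{a,b+1}+B^{a,0}B^{0,b},\qquad J^b(\varphi)=\ell^{b+1}(\varphi)+\ell^0(\varphi)B^{0,b}.
\]
\end{lemma}

\begin{proof}
Let first $t=0$. By \eqref{B0}, the $B^{a,b}$ are the matrices of multiplication operators, and $I^{a,b}=0$ says that $e^{-\beta^2(\psi+\psi')/2}=e^{-\beta^2\psi/2}e^{-\beta^2\psi'/2}$. Next, $\langle e^{\beta\cdot z}\rangle_k=e^{-\beta^2\psi/2}A_k(\beta)$. So $J^b(e^{\beta\cdot z})=0$ is the Fourier expansion of $A_k(\beta)(1-e^{-\beta^2\psi/2})/\psi$. This function is smooth in the open cube, so we may differentiate in $\beta$ to reach every $\varphi$.

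From \eqref{rauch} and \eqref{ldot} we compute
\begin{align*}
\dot I^{a,b}&=HI^{a+1,b}+I^{a,b+1}H+I^{a,0}HB^{0,b}+B^{a,0}HI^{0,b},\\
\dot J^b(\varphi)&=J^{b+1}(\varphi)H+J^0(\varphi)HB^{0,b}-J^{b+1}(X\varphi)-J^0(X\varphi)B^{0,b}+\ell^0(X\varphi)I^{0,b}.
\end{align*}
Since $H$ and $X$ are $O(t)$, the lemma follows by induction on the order in $t$.
\end{proof}

\subsection{The graph sum and the recursion}

Each sheet has its own conjugated times, defined by
\begin{equation}
-\ln v_k(\psi)=\sum_{a\ge0}\tilde t_{k,a}\psi^a .
\end{equation}
As usual, $\kappa_0=2g_v-2+n_v$ at a vertex $v$ of type $(g_v,n_v)$.

\begin{theorem}\label{thgraph}
Off the walls, $Z_{g,n}(\alpha)$ equals
\begin{equation}\label{graph}
\boxed{\sigma^{g-1}\sum_\Gamma\sum_{(k^v)}\frac{\iota_{\Gamma*}}{\#\Aut\,\Gamma}\Big[\prod_ve^{\sum_a\tilde t_{k^v,a}\kappa_a}\prod_{e=(v,v')}B_{k^vk^{v'}}(\psi,\psi')\prod_i\langle e^{\alpha_i\cdot z}\rangle_{k^{v(i)}}(\psi_i)\Big]}
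\end{equation}
Each vertex $v$ is labelled by a sheet $k^v$, and $v(i)$ is the vertex of the leg $i$. The labels of vertices without legs are summed by $\sum^+$. The remaining sum is a Fourier series in $\alpha$.
\end{theorem}

\begin{proof}
Call the sum $G_{g,n}$. By Lemma~\ref{lemsum}, it can also be defined as follows: multiply by $\prod_ve^{2\pi\ii\delta^v\cdot k^v}$, sum over all labels as a distribution in $(\alpha,\delta)$, and let $\delta\to0$ through positive values. In this form, the order of summation plays no role.

At $t=0$, substituting \eqref{witten} into \eqref{zero} gives $G_{g,n}$, by \eqref{B0} and \eqref{v0}. The sums $\sum^+$ converge absolutely here, because the Fourier coefficients of $\beta^{2j}$ on $[-\frac12,\frac12]$ are $O(m^{-2})$. Since $\Phi=O(t)$, equation \eqref{ode} and Lemma~\ref{lemlight} determine all the $Z_{g,n}$ off the walls from their values at $t=0$. So it suffices to show that $G$ satisfies \eqref{ode}.

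Apply the right side of \eqref{ode} to $G_{g,n+1}$. Apart from polynomial factors, $\epsilon$ only adds small positive numbers to the $\delta^v$ of the vertex carrying the leg $n+1$. By Lemma~\ref{lemsum}, we may differentiate and take the limit term by term, provided that this vertex is summed by $\sum^+$ when it has no other leg. The factor of the leg $n+1$ becomes
\[
w_k(\psi)=\frac1{N!}\big\langle\Delta\,T\,e^{-f}\big\rangle_k .
\]
Differentiating \eqref{curve} gives $\psi\,\dot v_k=H_kv_k-w_k$, that is,
\begin{equation}\label{wv}
\frac{w_k(\psi)}{v_k(\psi)}=H_k+\sum_{a\ge0}\dot{\tilde t}_{k,a}\psi^{a+1}.
\end{equation}
We now apply $\varpi_*$. A graph with $n+1$ legs arises from a graph $\Gamma$ with $n$ legs in one of three ways.

\emph{The new leg is attached to a vertex of $\Gamma$, with label $k$.} Since $\kappa_a=\varpi^*\kappa_a+\psi_{n+1}^a$, the vertex factor is the old one divided by $v_k(\psi_{n+1})$. By \eqref{wv}, the push-forward has two parts. The first inserts $\sum_a\dot{\tilde t}_{k,a}\kappa_a$, which gives the derivative of the vertex factor. The second is given by the string equation: it replaces the factor $c(\psi)$ of one half-edge or leg at this vertex by $H_k\,(c(\psi)-c(0))/\psi$.

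\emph{The new leg lies on a trivalent rational vertex inserted in an edge.} If this vertex has label $m$, it contributes $w_m(0)/v_m(0)=H_m$, and $m$ is summed by $\sum^+$. The edge factor becomes $B(\psi,0)HB(0,\psi')$. Adding the string terms from the two ends of the edge gives $\dot B(\psi,\psi')$, by \eqref{rauch}.

\emph{The new leg lies on a trivalent rational vertex inserted in the leg $i$.} We sum over the label of this vertex first. By \eqref{shape}, the phases in \eqref{bern} are $\alpha_{i,a}+\frac12\in(0,1)$. So this Fourier series is smooth in $\alpha_i\in\A$, with polynomial bounds in the other labels, and it equals $\sum^+$. With $\varphi=e^{\alpha_i\cdot z}$, the leg factor becomes $\ell^0(\varphi)HB(0,\psi)$. After adding the string term, the coefficient of $\psi^a$ is
\[
\ell^{a+1}(\varphi)H+\ell^0(X\varphi)B^{0,a}=\ell^{a+1}(\varphi)H-\ell^{a+1}(X\varphi)=\dot\ell^a(\varphi),
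\]
by Lemma~\ref{lemid} and \eqref{ldot}.

The total is $\dot G_{g,n}$, by the Leibniz rule.
\end{proof}

It remains to pass to the recursion. For a local spectral curve with finitely many sheets, the result of \cite{E2} and \cite[\S3]{DOSS} reads as follows in our normalisation. The form $W_{g,n}$ is the integral over $\Mb_{g,n}$ of the sum \eqref{graph}, without the sign $\sigma^{g-1}$, and with the factor of the leg $i$ replaced by $\sum_a\psi_i^a\,\Xi_{k^{v(i)},a}(q_i)$. The one-form $\Xi_{k,a}$ has polar part $(2a+1)!!\,d\zeta/\zeta^{2a+2}$ on the sheet $k$, and it is regular on the other sheets.

This is a formal identity in the coefficients of $y$ and $B$. The only properties of summation over sheets that it uses are linearity, exchange of the order of summation, and $\sum_l\delta_{kl}F(l)=F(k)$. By Lemma~\ref{lemsum}, it therefore holds with $\sum^+$.

Taking the residue against $c^\vee(\zeta_i)$ on a sheet replaces the leg factor by $c(\psi_i)$. The right side of \eqref{mainformula} is thus the integral of \eqref{graph} against $\prod_ie^{P_i^2\psi_i/2}$. By Theorem~\ref{thgraph}, this is $V_{g,n}$, and Theorem~\ref{main} is proved. \qed

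\section{Examples}\label{secex}

\subsection{A direct check}

Take $N=1$, $(g,n)=(1,1)$ and $T=tz^3$, and work modulo $t^2$. Only $d=0$ occurs, so $\nu=\alpha+s$. With $w=2\pi\ii k$, equations \eqref{gauss} and \eqref{rauch} give
\begin{align*}
\frac{\langle e^{\alpha z}\rangle_k}{v_k}&=e^{\nu w-\alpha^2\psi/2}\Big(1+3t\nu\big(w^2-\psi-(\alpha-s)w\psi\big)+O(\psi^2)\Big),\\
B^{0,0}_{kk}&=\frac1{24}+t\psum_{j\ne0}\frac{(w+2\pi\ii j)^3-w^3}{(2\pi j)^4}=\frac1{24}+t\Big(\frac12-\frac w4\Big).
\end{align*}
By the recursion, the polar part of $W_{1,1}$ on the sheet $k$ is
\[
\frac{d\zeta}{v_k(0)}\Big(\frac1{8\zeta^4}+\frac{\tilde t_{k,1}}{24\zeta^2}+\frac{B^{0,0}_{kk}}{2\zeta^2}\Big).
\]
Using $\sum_kw^je^{\nu w}=\delta^{(j)}(\nu)$, Theorem~\ref{main} gives
\begin{equation}\label{exV}
V_{1,1}=\Big(\frac{1+P^2-s^2}{48}+\frac t4\Big)\delta(\nu)-t\,\frac{2+P^2-s^2}8\,\delta'(\nu).
\end{equation}

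On the geometric side, $\U_{1,1}$ is the universal curve over $\Mb_{1,1}$. Let $\theta_0$ be the class of its zero section plus $p^*\psi_1$. Then
\[
\theta=u\nu+\theta_0-\tfrac12s^2\psi_1,\qquad\kappa[z^3]=6\theta_0^2-6u\theta_0,\qquad\int\theta_0^2=\int\theta_0\psi_1=\frac1{24},
\]
and these give \eqref{exV} again. The term $t/4$ would change sign if the limit in $\sum^+$ were taken from the other side. Its sign records that $E$ has positive degree on the contracted components.

\subsection{Specialisation to a fixed curve}

In cohomological degree zero, only the trivial graph contributes to \eqref{graph}. By \eqref{const}, the integral of $\exp(\theta+\kappa[T])$ over a fibre of $p$ is
\begin{equation}
\sigma^{g-1}\sum_k\det\big(1-X''(z_k)\big)^{g-1}\Big(\frac{e^{f(z_k,0)}}{\Delta(z_k)}\Big)^{\chi_{g,n}}\prod_i\det_{a,b}\big(e^{\alpha_{i,a}z_{k,b}}\big).
\end{equation}
This is Witten's formula for intersection pairings \cite{W2,JK,Me}, in its parabolic form for $U(N)$.

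\subsection{Specialisation to the Weil--Petersson form}

For $T=2\pi^2\psi^2$, the measure is $\exp(\theta+2\pi^2\kappa_1+\frac12\sum P_i^2\psi_i)$. Here $X=0$, so $B$ is given by \eqref{B0}, and
\begin{equation}
y_k(\zeta)=\Delta(2\pi\ii k)\,e^{-2\pi\ii s|k|}\ \frac{\sin2\pi\zeta}{2\pi}.
\end{equation}
Each sheet is thus a rescaled copy of the spectral curve of Mirzakhani's recursion, and the sheets interact only through $W_{0,2}$.

\subsection{Specialisation to single-trace potentials}

Put $R(\psi)=1-\psi B(0,\psi)$. For any $T$, the identities $I^{a,b}=0$ say that
\begin{equation}
B(\psi,\psi')=\frac{1-R(\psi)^{\mathsf T}R(\psi')}{\psi+\psi'} .
\end{equation}
Suppose now that $X(z)=\sum_ah(z_a)$, with the rest of $T$ arbitrary. Write $h[z,z']=(h(z)-h(z'))/(z-z')$ and $\eta=(-1)^{N-1}$. For $j\in\Z+\frac{N-1}2$, let $w$ solve $w=2\pi\ii j+h'(w)$, and set
\begin{equation}
L_j(z)=\frac{e^{(z-w)/2+h[w,z+\psi]-h[z,z+\psi]}-\eta\,e^{-(z+w)/2+h[w,z]}}{(z-w)\sqrt{1-h''(w)}} .
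\end{equation}
The numerator vanishes at $z=w$, so $L_j$ is entire at each order in $t$.

\begin{proposition}
In this case $R_{kl}(\psi)=\big\langle\prod_aL_{k_a}(z_a)\big\rangle_l$.
\end{proposition}

\begin{proof}
Equation \eqref{rauch} and $I^{0,b}=0$ give $\dot R=[R,H]/\psi+[B^{0,0},H]R$, where the brackets are commutators. Let $R_0=R|_{t=0}$, and let $x$ be the diagonal matrix of the $x_k$. Then $Re^{-x/\psi}=SR_0$, where $\dot S=([B^{0,0},H]-H/\psi)S$. So $S=1+O(t)$ contains no positive power of $\psi$.

Together with $R(0)=1$, this property characterises $R$ among power series with elementary entries. Indeed, for two solutions, $R'R^{-1}=S'S^{-1}$ is independent of $\psi$. The proposed matrix is the $N$-th exterior power of its one-variable version, so it suffices to check the two properties in one variable.

At $\psi=0$, the numerator of $L_j$ is $e^{-(z+w)/2+h[w,z]}(e^{z-h'(z)}-\eta)$. By \eqref{const}, this gives $R(0)=1$.

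For the second property, put
\[
U(z)=e^{h[w,z]-h(z)/\psi}=e^{-h(w)/\psi}\,e^{-h[w,z](z-w-\psi)/\psi},\qquad U_1(z)=\frac{U(z)-e^{-h(w)/\psi}}{z-w-\psi}.
\]
At each order in $t$, both are polynomials in $z$ and $1/\psi$. Up to a factor independent of $z$ and $\psi$, the function $e^{-h(z)/\psi}L_j(z)$ equals
\[
\frac{e^{z/2}e^{-h(w)/\psi}-\eta\,e^{-z/2}U(z)}{z-w}+e^{z/2}U_1(z+\psi).
\]
Replacing the last term by $\eta\,e^{-z/2}U_1(z)$ does not change the value of $e^{-\psi\partial_z^2/2}$ at the points $2\pi\ii l$. Call the resulting function $\varphi$. It contains no positive power of $\psi$.

At each order in $t$, the function $\varphi$ is entire and its coefficient of $e^{z/2}$ vanishes at infinity. It is therefore a combination of the functions
\[
\int_{-1/2}^{1/2}\beta^be^{\beta(z-2\pi\ii j)}d\beta\qquad\text{and}\qquad z^be^{-z/2}.
\]
Each of these satisfies $[e^{-\psi\partial_z^2/2}\varphi](2\pi\ii l)=\sum^+_m\varphi(2\pi\ii m)(R_0)_{ml}$. For the first kind this is Parseval's formula. For the second it is the Fourier expansion used in Lemma~\ref{lemid}, in the limit $\beta\downarrow-\frac12$, which is the limit that $\sum^+$ takes. Hence $S$ contains no positive power of $\psi$.
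\end{proof}

\section{Other properties}

\begin{itemize}
\item \emph{Matrix integral.} The radial part of the Laplacian on $N\times N$ matrices is $\Delta^{-1}\nabla^2\Delta$. So $e^{-x_k/\psi}v_k(\psi)/\Delta(2\pi\ii k)$ is the normalised formal matrix integral
\[
\int dM\ \exp\Big(\frac{\frac12\mathrm{Tr}(M-2\pi\ii k)^2-X(M)}{\psi}-f(M,\psi)\Big).
\]
This is an integral of Kontsevich type, whose external field is the label of the sheet.

\item \emph{Curves without marked points.} Let $g\ge2$, and let $d-N(g-1)$ be prime to $N(2g-2)$. Then semistable sheaves are stable, and one has the spaces of Caporaso \cite{Ca} and Schmitt \cite{Sc} over $\Mb_g$. After a twist by a power of $\omega_\pi$, the number $s_0=d/(N(2g-2))$ lies in $(-\frac12,\frac12)$. The proof of Lemma~\ref{lemlight} applies with $n=0$ and $s$ slightly below $s_0$. Hence the integrals of twist-invariant polynomials in the Mumford classes on these spaces also follow from $V_{g,1}$. One uses \eqref{pull} and inserts $\psi_1\Delta(\xi_1)/(N!\,(2g-2))$.

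\item \emph{Walls.} The sum \eqref{graph} is a distribution on all of $\A^n$, and it satisfies \eqref{ode} everywhere. So a single family $W_{g,n}$ gives the volumes in all degrees and all stability chambers, and it extends them across the walls.
\end{itemize}

\section{Conclusion}

Eynard's recursion for Mumford volumes holds for curves with a vector bundle of any rank and for the full set of Mumford classes. As on $\Mb_{g,n}$, the classes containing $\omega$ change only the function $y$. The other classes move the branch points, and $W_{0,2}$ follows them by Rauch's formula.

Some questions remain. Theorem~\ref{thgraph} is proved in cohomology and not in the Chow ring. We have not interpreted the terms supported on the walls geometrically. Finally, the spectral curve suggests a version for any reductive group, but our proof uses torsion-free sheaves and applies only to $GL_N$.

\end{document}
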